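\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\df}{\operatorname{def}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ex}{\mathbb{E}}

\allowdisplaybreaks

\title{Exact Maximum Weight $b$-Matchings\\ with Near-Linear Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study maximum weight $b$-matchings in a general multi-graph on $n$ vertices whose edges are split between two players. For integer weights in $[1,W]$, we give a deterministic protocol that finds an \emph{exact} optimum $M_G$ with $\tilde O(W\cdot\max(|M_G|,n))$ bits of communication. In particular, a maximum matching of a general graph can be found with $O(n\log^3 n)$ bits, which is optimal up to logarithmic factors. A near-linear bound was known for bipartite graphs, by the work of Blikstad \emph{et al.}~\cite{BBEMN22}; for general graphs the best bound was, to our knowledge, $\tilde O(n^{3/2})$. The same algorithm finds a maximum matching with $O(n^{3/2}\log n)$ quantum queries. This improves on the $O(n^{7/4})$ bound of Kimmel and Witter~\cite{KW21} and is optimal up to the logarithm. Our method runs a centre-of-gravity cutting plane procedure inside Edmonds' blossom algorithm. A small charge on each explored vertex ensures that the blossom structure is seldom rebuilt.
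\end{abstract}

\paragraph*{Keywords} Maximum weight matching, $b$-matching, communication complexity, query complexity

\section{Introduction}

Many matching algorithms for large graphs keep a sparse subgraph and enlarge it only with edges that fail some test. In this paper we show that a near-linear number of such insertions is enough to reach an exact maximum weight $b$-matching in a general graph. From this we derive nearly optimal communication and query algorithms.

\paragraph*{Structural Result for Underfull Edges}

Our starting point is the work of Huang and Sellier~\cite{HS22}, which builds on~\cite{BS15,Bernstein20}. They call an edge \emph{underfull} when its endpoints have low weighted degrees in the current subgraph. By collecting underfull edges during one pass over a random-order stream, they obtain a $2-\frac1{2W}+\varepsilon$ approximation of the maximum weight $b$-matching, with memory near-linear in the number of vertices and the size of the output. For simple matchings, the best ratio achievable in one pass has since been determined: it is $1+\varepsilon$ in random order~\cite{FHM26} and $2$ in adversarial order~\cite{AJX26}.

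We ask what the same budget of edges achieves without the restriction to one pass. If the test can be chosen afresh after every insertion, can the loss be removed altogether?

Throughout, $G=(V,E)$ is a loopless multi-graph on $n\ge2$ vertices. An edge is written $(u,v,w)$, where $w\in\{1,\dots,W\}$ is its weight. Each vertex $v$ has an integer capacity $b_v\ge1$, and we put $N=\sum_v b_v$. A \emph{$b$-matching} is a sub-multi-set of $E$ with at most $b_v$ edges at each vertex $v$; each edge can thus be used only once. We write $M_G$ for a $b$-matching of maximum weight. The notation $\tilde O$ hides factors polylogarithmic in $N$ and $W$. An algorithm knows $V$, $b$ and $W$, and it learns about $E$ as follows.

\begin{definition}\label{def:probe}
A \emph{probe} specifies a set $T$ of triples $(u,v,w)$. The answer is an edge of $G$ whose triple lies in $T$ and which has not been returned before, or the statement that there is no such edge. If there are several, an adversary chooses one.
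\end{definition}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that finds a maximum weight $b$-matching of any multi-graph with integer weights in $[1,W]$ using $O(W\cdot N\log^2N)$ probes. A variant uses $O(W\cdot\max(|M_G|,n)\cdot\log^4N)$ probes.
\end{theorem}

\paragraph*{Algorithmic Results in Communication and Query Models}

In the two-party model, the edges are split arbitrarily between Alice and Bob. They exchange messages until both know an optimal solution. The communication complexity of matching has been studied since the work of Hajnal, Maass and Tur\'an~\cite{HMT88}; see also~\cite{IKLSW12}. For bipartite graphs it was settled by Blikstad, van den Brand, Efron, Mukhopadhyay and Nanongkai~\cite{BBEMN22}, who gave a protocol with $O(n\log^2n)$ bits. The case of general graphs remained open. The best bound we know of is $\tilde O(n^{3/2})$, which comes from simulating the $O(\sqrt n)$ phases of the algorithm of Micali and Vazirani~\cite{MV80}.

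\begin{theorem}\label{thm:communication}
There is a deterministic two-party protocol that finds a maximum matching of a general graph with $O(n\log^3n)$ bits. More generally, a maximum weight $b$-matching can be found deterministically with $\tilde O(W\cdot\max(|M_G|,n))$ bits.
\end{theorem}

The first bound is within a factor $O(\log^2 n)$ of optimal, since Alice may hold an arbitrary perfect matching that Bob has to learn. Our second application determines the quantum query complexity of matching up to one logarithm. Here a \emph{cut query} returns the number of edges leaving a given set of vertices.

\begin{theorem}\label{thm:query}
A maximum matching of a general simple graph can be found
\begin{enumerate}[(i)]
\item with bounded error, using $O(n^{3/2}\log n)$ quantum queries to the adjacency matrix;
\item deterministically, using $O(n\log^3n)$ cut queries.
\end{enumerate}
\end{theorem}

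For (i), a lower bound of $\Omega(n^{3/2})$ is proved in~\cite{BDFLS04,Zhang05}. The previous upper bounds were $\tilde O(n^{3/2})$ for bipartite graphs~\cite{BBEMN22} and $O(n^{7/4})$ for general graphs~\cite{KW21}.

\begin{remark}
As in~\cite{HS22}, our bounds are meant for small weights. We do not know whether the factor $W$ can be replaced by $\log W$, as it can for bipartite graphs~\cite{BBEMN22}. Local computation is free in all the models above, and we make no claim about running time.
\end{remark}

\paragraph*{Technical Overview}

The bipartite protocol of~\cite{BBEMN22} rests on K\H{o}nig--Egerv\'ary duality. The small fractional vertex covers of the known edges form a convex body of dimension $n$. Any edge that violates the centre of gravity removes a constant fraction of the volume, so few edges are needed. In a general graph the dual also has a variable for every odd set of vertices, and the argument fails.

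We let Edmonds' algorithm~\cite{Edmonds65a} choose the odd sets. It divides the vertices into outer blossoms, inner vertices and unexplored vertices. Between the outer blossoms and the inner vertices the problem is bipartite, so edges of this kind can be paid for by a volume argument. We set up the volume so that shrinking a blossom and augmenting the matching never increase it. Exploring a vertex, however, may multiply it by a polynomial factor. This is the main difficulty, because a single augmentation can return almost every vertex to the unexplored state.

To limit repeated exploration, we charge $\gamma$ for each explored vertex, where $\gamma n$ is roughly the number of augmentations still missing. We explore only from the region $R$ in which the supply of unmatched vertices can pay these charges. Each exploration then lowers a second potential by $\gamma$. As the range of that potential is $O(\gamma n)$, there are only $O(n)$ explorations before $\gamma$ can be halved. It remains to show that the centre of gravity never asks us to explore from outside $R$. We obtain this by using the larger charge $2\gamma$ in the volume argument, which gives exponential tails to the coordinates outside $R$ (Claim~\ref{claim:decay}).

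Section~\ref{sec:matching} carries out this plan in a form that allows every edge to be replaced by Tutte's gadget~\cite{Tutte54}. Section~\ref{sec:weighted} uses that form to handle capacities and weights. Section~\ref{sec:applications} gives the applications.

\paragraph*{Related Work}

Edge-degree constrained subgraphs were introduced by Bernstein and Stein~\cite{BS15} and were applied to random-order streams in~\cite{Bernstein20,AB21,HS22}. The $1+\varepsilon$ approximation of Farhadi, Hajiaghayi and Mahdavi~\cite{FHM26} also adds edges that violate a regularized dual. Both~\cite{HS22} and~\cite{FHM26} deal with odd cycles through a random bipartition, which does not give exact solutions. Some adaptivity is necessary for exactness, since one adversarial pass requires $\Omega(n^2)$ bits~\cite{FKMSZ05}. A recent preprint~\cite{OpenAI26} announces an algorithm for maximum matching in general graphs that runs in time $(n+|E|)^{1+o(1)}$. That statement is in terms of the number of edges and does not give a bound of the kind studied here.

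Several of our ingredients are borrowed. Cutting planes were used to save communication in~\cite{VWW20,BBEMN22}. Our frames and their three operations come from Edmonds' algorithm and the Gallai--Edmonds decomposition (see~\cite{LP86}). Charging each vertex a small amount resembles the use of sink capacities in expander pruning~\cite{SW19}. The reduction of weighted matching to $W$ unweighted problems is due to Huang and Kavitha~\cite{HK12} and to Pettie~\cite{Pettie12}. We prove a version of it for $b$-matchings with unknown edges.

\section{Underfull Edges for Matchings}\label{sec:matching}

In this section graphs are unweighted. The \emph{deficiency} $\df(H)$ of a graph $H$ is the number of vertices missed by a maximum matching. A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching; a single vertex is factor-critical. We write $(s)_+=\max(s,0)$.

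\begin{definition}\label{def:instance}
An \emph{instance} consists of a known graph $H$, a non-empty set $K\subseteq V(H)$ of \emph{terminals}, and an unknown finite multi-set of \emph{hidden edges}. A hidden edge $e$ is a pair $\{\alpha,\beta\}$ of disjoint non-empty sets of terminals; it \emph{joins} each vertex of $\alpha$ to each vertex of $\beta$. Its \emph{gadget} consists of two new non-terminal vertices $e'$ and $e''$, the edge $e'e''$, all edges from $e'$ to $\alpha$, and all edges from $e''$ to $\beta$. When $e$ is \emph{revealed}, its gadget is added to $H$ and $e$ is no longer hidden. We write $H^*$ for the graph in which all hidden edges are revealed.
\end{definition}

For ordinary matchings, the reader may think of $H$ as starting with no edges, of $K$ as $V$, and of $\alpha,\beta$ as singletons. Then $H^*$ is $G$ with every edge subdivided twice, and it has the same deficiency as $G$.

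In this section $N\ge2$ is any upper bound on $|K|$. At all times,
\begin{equation}\label{eq:def}
\df(H^*)\le\df(H)\le\df(H^*)+N .
\end{equation}
Indeed, a matching of $H$ extends to $H^*$ by the edges $e'e''$, and restricting a matching of $H^*$ to $H$ uncovers only terminals.

\begin{definition}\label{def:witness}
A \emph{witness} is a pair $(\cA,S)$, where $\cA$ is a family of disjoint subsets of $V(H)$ of odd size, $S\subseteq V(H)$ is disjoint from all of them, and every edge of $H$ leaving a set of $\cA$ ends in $S$. A hidden edge is \emph{underfull} for this witness if it joins a vertex of some $B\in\cA$ to a vertex outside $B\cup S$.
\end{definition}

In this section, a probe submits a witness and receives an underfull hidden edge, if there is one. A negative answer gives the easy direction of the Tutte--Berge formula.

\begin{proposition}\label{prop:duality}
If no hidden edge is underfull for the witness $(\cA,S)$, then $\df(H^*)\ge|\cA|-|S|$.
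\end{proposition}

\begin{proof}
Take a maximum matching of $H^*$ and delete the gadgets of the hidden edges. Whenever $e'$ and $e''$ were both matched to terminals, pair these two terminals with each other. If only one of $e',e''$ was matched to a terminal, the other was unmatched. We thus obtain disjoint pairs in $V(H)$ that miss at most $\df(H^*)$ vertices. Each pair is an edge of $H$ or is joined by a hidden edge. Every $B\in\cA$ is odd, so it contains a missed vertex or a vertex paired outside $B$. In the second case the partner lies in $S$.
\end{proof}

Our algorithm maintains the following structure on the known graph.

\begin{definition}\label{def:frame}
A \emph{frame} $(U,I,\cO)$ of $H$ is a partition of $V(H)$ into a set $U$ of \emph{unexplored} vertices, a set $I$ of \emph{inner} vertices, and a family $\cO$ of \emph{outer} sets, such that:
\begin{enumerate}[(i)]
\item $H[U]$ has a perfect matching;
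\item $H[B]$ is factor-critical for every $B\in\cO$;
\item $|\Gamma(X)|\ge|X|+1$ for every non-empty $X\subseteq I$, where $\Gamma(X)$ is the family of outer sets adjacent to $X$ in $H$.
\end{enumerate}
Inner vertices and outer sets are called \emph{parts}. We put $D=|\cO|-|I|$.
\end{definition}

Adding edges to $H$ preserves a frame. By Hall's theorem, $I$ can be matched to distinct outer sets while avoiding any one prescribed outer set. By (i) and (ii), this extends to a matching of $H$ that misses exactly $D$ vertices, among them any one prescribed vertex of $\bigcup\cO$. In particular,
\[ D\ge\df(H)\ge\df(H^*). \]
The goal of this section is the following theorem. Its bound does not depend on the number of non-terminal vertices.

\begin{theorem}\label{thm:cardinality}
With $O(N\log^2N)$ probes, one can deterministically reach a graph $H$ and a frame $(U,I,\cO)$ such that $(\cO,I)$ is a witness with no underfull hidden edge. In particular, $D=\df(H)=\df(H^*)$.
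\end{theorem}

We modify frames by three operations.

\begin{description}
\item[Grow$(B,v)$] applies when $v\in U$ is adjacent to $B\in\cO$. Let $v'$ be the partner of $v$ in a perfect matching of $H[U]$. Make $v$ inner and make $\{v'\}$ an outer set. We call the operation \emph{costly} if $v$ or $v'$ is a terminal.
\end{description}
For two distinct adjacent outer sets $B$ and $B'$, put $\Gamma'(X)=\Gamma(X)\setminus\{B,B'\}$. Exactly one of the following applies.
\begin{description}
\item[Shrink$(B,B')$] applies when $|\Gamma'(X)|<|X|$ for some $X\subseteq I$. Take an inclusion-minimal such $X$, and merge $X$ and all sets of $\Gamma(X)$ into one outer set.
\item[Augment$(B,B')$] applies otherwise. Take an inclusion-maximal $X\subseteq I$ with $|\Gamma'(X)|=|X|$, possibly empty. Move $X$, $B$, $B'$ and all sets of $\Gamma'(X)$ to $U$.
\end{description}

\begin{proposition}\label{prop:operations}
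Each operation produces a frame. In Shrink, we have $B,B'\in\Gamma(X)$ and $|\Gamma(X)|=|X|+1$. Augment lowers $D$ by $2$, and the other operations preserve $D$.
\end{proposition}

\begin{proof}
For Grow, only (iii) needs an argument. The vertex $v$ is adjacent to both $B$ and $\{v'\}$. Adding $v$ to a non-empty set of old inner vertices adds the new neighbour $\{v'\}$.

For Shrink, we have $|X|+1\le|\Gamma(X)|\le|\Gamma'(X)|+2\le|X|+1$, which proves the second statement. Let $C$ be the merged set and let $z\in C$. If $z$ lies in $B''\in\Gamma(X)$, use (iii) to match $X$ onto $\Gamma(X)\setminus\{B''\}$. If $z\in X$, use the minimality of $X$ and Hall's theorem to match $X\setminus\{z\}$ onto $\Gamma'(X)$, and add an edge between $B$ and $B'$. In both cases (ii) completes a perfect matching of $C\setminus\{z\}$. So $H[C]$ is factor-critical. Next, a non-empty $Y\subseteq I\setminus X$ satisfies
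\[|\Gamma(Y)\setminus\Gamma(X)|=|\Gamma(X\cup Y)|-|X|-1\ge|Y|.\]
If $\Gamma(Y)$ meets $\Gamma(X)$, then $C$ is a further neighbour of $Y$. Otherwise $Y$ keeps all its neighbours. Hence (iii) holds.

For Augment, Hall's theorem matches $X$ onto $\Gamma'(X)$. Together with an edge between $B$ and $B'$ and with (ii), this gives a perfect matching of the moved vertices. For a non-empty $Y\subseteq I\setminus X$, the maximality of $X$ gives $|\Gamma'(X\cup Y)|\ge|X|+|Y|+1$. So $Y$ keeps at least $|Y|+1$ neighbours. The statements about $D$ follow by counting.
\end{proof}

The algorithm works in phases, with $\gamma=2^{-1},2^{-2},\dots,2^{-J}$, where $J$ is the least integer such that $2^J>5N$. We now fix a phase and set
\[ L=\frac{100\ln N}{\gamma}. \]
Since $1/\gamma\le10N$ and $N\ge2$, we have $L+1\le1000N^2\le N^{12}$.

\begin{definition}\label{def:height}
A \emph{height function} of a frame is a map $y:V(H)\to[0,L]$ that is zero on $U$, takes a constant value $y(B)$ on each outer set $B$, and satisfies $y(a)\ge y(B)$ whenever $a\in I$ is adjacent to $B\in\cO$. For $0\le\rho\le1$, let
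\[F_\rho(y)=\sum_{B\in\cO}y(B)-\sum_{a\in I}y(a)-\rho\sum_{v\in K}y(v).\]
For a union $Y$ of parts, put $f_\rho(Y)=F_\rho(\mathbf 1_Y)$, using the same formula. We call $Y$ \emph{closed} if $\mathbf 1_Y$ is a height function.
\end{definition}

Unions and intersections of closed sets are closed, and $f_\rho$ is additive on disjoint unions. The level sets $\{y>s\}$, $s\ge0$, of a height function are closed, and
\begin{equation}\label{eq:layers}
F_\rho(y)=\int_0^L f_\rho(\{y>s\})\,ds .
\end{equation}
If $Y$ is closed, the inner vertices outside $Y$ are adjacent to no outer set in $Y$. By (iii), there are then at least as many outer sets as inner vertices outside $Y$. Therefore
\begin{equation}\label{eq:closed}
f_\rho(Y)\le f_0(Y)\le D\qquad\text{for every closed set $Y$.}
\end{equation}

We use two potentials. The first one is
\[\Pi=\max\{f_\gamma(Y): Y\text{ closed}\}.\]
By additivity, the intersection of two maximizers is a maximizer. Let $R$ be the smallest maximizer. All values of $f_\gamma$ are multiples of $\gamma$, so
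\begin{equation}\label{eq:gap}
f_\gamma(Y)\le\Pi-\gamma\qquad\text{for every closed set $Y$ that does not contain $R$.}
\end{equation}

The second potential is a weighted volume in $\mathbb R^K$. Say that a height function $y$ \emph{fits} $x\in\mathbb R^K$ if $|x_v-y(v)|\le1/2$ for all $v\in K$. Let $\Omega$ be the set of points that some height function fits, and put
\[\Phi(x)=\max\{F_{2\gamma}(y): y\text{ fits }x\},\qquad Z=\int_\Omega e^{\Phi(x)}\,dx,\]
with $\Phi=-\infty$ outside $\Omega$. The set $\Omega$ is a full-dimensional polytope contained in $[-\frac12,L+\frac12]^K$, and $\Phi$ is concave. Thus $e^\Phi/Z$ is a log-concave probability density. We write $\Ex$ for expectation under this density and $\bar x=\Ex[x]$ for its centre of gravity. We will use the log-concave form of Gr\"unbaum's theorem.

\begin{proposition}[see~\cite{Grunbaum60,LV07}]\label{prop:grunbaum}
Under a log-concave probability density on $\mathbb R^d$, every closed half-space containing the centre of gravity has probability at least $1/e$.
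\end{proposition}

An \emph{update} is one of the three operations, the addition of an edge to $H$, or the addition of two new adjacent non-terminal vertices to $H$ and to $U$.

\begin{lemma}\label{lem:potentials}
The potentials have the following properties.
\begin{enumerate}[(a)]
\item $D-\gamma N\le\Pi\le D$, and $L(D-2\gamma N)\le\ln Z\le LD+N\ln(L+1)$.
\item An update other than a costly Grow increases neither $\Pi$ nor $Z$.
\item A costly Grow$(B,v)$ with $B\subseteq R$ lowers $\Pi$ by at least $\gamma$, and raises $\ln Z$ by at most $2\ln(L+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The upper bounds follow from~\eqref{eq:layers} and~\eqref{eq:closed}. For the lower bounds, use the closed set $Y=V(H)\setminus U$ and the height function $L\cdot\mathbf 1_Y$. The latter fits every point of a unit cube.

(b) Let $y'$ be a height function after the update. Suppose first that the update is not a Grow. We claim that $y'$, restricted to the old vertices, was a height function before the update and had the same value of $F_\rho$. This is clear for the addition of an edge or of two vertices. After Shrink, $y'$ is constant on $X\cup\bigcup\Gamma(X)$, so the old constraints at $X$ hold with equality. The other old constraints are implied by new ones, and $F_\rho$ is the same because $|\Gamma(X)|-|X|=1$. After Augment, $y'$ vanishes on all moved vertices. These include $X$ and all sets of $\Gamma(X)$, so again the old constraints hold and $F_\rho$ is the same.

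For Grow$(B,v)$, let $y$ be obtained from $y'$ by setting the values at $v$ and $v'$ to zero. It is a height function of the old frame, and $F_\rho(y')\le F_\rho(y)$ because $y'(v')\le y'(v)$. If the operation is not costly, then $y$ and $y'$ agree on $K$.

In all these cases indicator functions are sent to indicator functions. So $\Pi$ does not increase, and $\Phi$ does not increase at any point.

(c) Keep the same $y$. If $v$ or $v'$ is a terminal, then
\[F_\rho(y')\le F_\rho(y)-\rho\, y'(v)\le F_\rho(y)-\rho\, y(B).\]
Apply this with $\rho=\gamma$ to the indicator of a new closed set. If the set contains $B$, its value is at most $\Pi-\gamma$. If it does not, the same bound follows from~\eqref{eq:gap}.

For $Z$, let $\Phi'$ be the new function. Then $\Phi'(x')\le\Phi(x)$ whenever $x$ is obtained from $x'$ by replacing the coordinates in $\{v,v'\}\cap K$ by arbitrary values in $[-\frac12,\frac12]$. These are at most two coordinates, and in $x'$ each of them ranges over an interval of length $L+1$. Integrating gives the bound.
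\end{proof}

A frame is \emph{stable} if no edge of $H$ joins two distinct outer sets, and no edge of $H$ joins an outer set contained in $R$ to $U$. To \emph{stabilize} a frame, we apply Shrink or Augment to edges of the first kind and Grow to edges of the second kind, recomputing $R$ each time. This uses no probe. It terminates because each operation lowers the triple $(D,|U|,|\cO|)$ lexicographically.

The next lemma chooses the witness to submit. It is the step that ties the two potentials together.

\begin{lemma}\label{lem:witness}
Every stable frame has a witness $(\cA,S)$ with $\cA\subseteq\cO$ and $S\subseteq I$ such that:
\begin{enumerate}[(a)]
\item $|\cA|-|S|\ge D-5\gamma N$;
\item every set of $\cA$ is contained in $R$;
\item $\bar x_u-\bar x_v\ge2$ for all terminals $u\in\bigcup\cA$ and $v\in I\setminus S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that lowering heights outside $R$ increases $F_{2\gamma}$. Fix $\theta\ge0$ and $0<\eta\le1$, and let $\varphi(s)=s-\eta(s-\theta)_+$. This map is non-decreasing and $1$-Lipschitz. Given a height function $y$, let $y^\varphi$ equal $y$ on $R$ and $\varphi\circ y$ elsewhere. Then $y^\varphi$ is a height function. Indeed, let $a\in I$ be adjacent to $B\in\cO$. If $B\subseteq R$, then $a\in R$ and neither value changes. Otherwise $y^\varphi(B)\le\varphi(y(a))\le y^\varphi(a)$.

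Let $Y_s=\{y>s\}\setminus R$. The set $R\cup Y_s$ is closed and $R$ maximizes $f_\gamma$, so $f_\gamma(Y_s)\le0$. Hence $f_{2\gamma}(Y_s)\le-\gamma|Y_s\cap K|$, and
\begin{equation}\label{eq:lower}
F_{2\gamma}(y^\varphi)-F_{2\gamma}(y)=-\eta\int_\theta^\infty f_{2\gamma}(Y_s)\,ds\ \ge\ \eta\gamma\sum_{v\in K\setminus R}(y(v)-\theta)_+ .
\end{equation}

\begin{claim}\label{claim:decay}
For every $v\in K\setminus R$, we have $\bar x_v\le(L-1)/2$.
\end{claim}

\begin{proof}
For $\theta\ge0$, define
\[\sigma_\theta(x)=\sum_{v\in K\setminus R}(x_v-\theta)_+,\qquad k_\theta(x)=|\{v\in K\setminus R: x_v>\theta\}|.\]
Take $\eta=1/2$, and let $x^\varphi$ be obtained from $x$ by applying $\varphi$ to the coordinates in $K\setminus R$. If $y$ fits $x$, then $y^\varphi$ fits $x^\varphi$, and the sum in~\eqref{eq:lower} is at least $\sigma_\theta(x)-k_\theta(x)/2$. Thus
\[\Phi(x^\varphi)\ge\Phi(x)+\tfrac\gamma2\,\sigma_\theta(x)-\tfrac\gamma4\,k_\theta(x).\]
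The map $x\mapsto x^\varphi$ sends $\Omega$ injectively into $\Omega$. It is piecewise affine with Jacobian $2^{-k_\theta(x)}$. As $\gamma/4+\ln2\le1$, a change of variables gives
\[1\ \ge\ \frac1Z\int_\Omega e^{\Phi(x^\varphi)}\,2^{-k_\theta(x)}\,dx\ \ge\ \Ex\left[\exp\left(\tfrac\gamma2\,\sigma_\theta-k_\theta\right)\right].\]
By Jensen's inequality, $\frac\gamma2\Ex[\sigma_\theta]\le\Ex[k_\theta]=-\frac{d}{d\theta}\Ex[\sigma_\theta]$. It follows that $\Ex[\sigma_\theta]\le N(L+1)e^{-\gamma\theta/2}$. At $\theta=L/2-1$ this is at most $N^{13}\cdot N^{-25}e^{1/4}\le1/2$. The claim follows from $\bar x_v\le\theta+\Ex[\sigma_\theta]$.
\end{proof}

The differential entropy of our density equals $\ln Z-\Ex[\Phi]$. It is at most the logarithm of the volume of $\Omega$, hence at most $N\ln(L+1)$. By concavity and Lemma~\ref{lem:potentials}(a),
\begin{equation}\label{eq:centre}
\Phi(\bar x)\ge\Ex[\Phi]\ge L(D-2\gamma N)-N\ln(L+1).
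\end{equation}
Take a height function attaining $\Phi(\bar x)$. By Claim~\ref{claim:decay}, it is at most $L/2$ on $K\setminus R$. Cap all its values outside $R$ at $L/2$, and call the result $\bar y$. This is the case $\eta=1$, $\theta=L/2$ of the construction above. So $\bar y$ is a height function that still fits $\bar x$, and $F_{2\gamma}(\bar y)\ge\Phi(\bar x)$ by~\eqref{eq:lower}.

For $\theta\in[L/2,L]$, let
\[\cA_\theta=\{B\in\cO:\bar y(B)>\theta\},\qquad S_\theta=\{a\in I:\bar y(a)>\theta\}\cup\{a\in I\cap K:\bar y(a)>\theta-3\}.\]
Every $B\in\cA_\theta$ is contained in $R$, which is (b). By stability, an edge of $H$ leaving $B$ ends at an inner vertex $a$, and $\bar y(a)\ge\bar y(B)>\theta$. So $(\cA_\theta,S_\theta)$ is a witness. For $u$ and $v$ as in (c) we have $\bar y(u)-\bar y(v)>3$, which gives (c).

It remains to choose $\theta$. A terminal $a$ satisfies $\theta-3<\bar y(a)\le\theta$ only for $\theta$ in an interval of length $3$. Using~\eqref{eq:closed} for the levels below $L/2$, we get
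\[\Phi(\bar x)\le F_0(\bar y)\le\frac{LD}2+\int_{L/2}^L\big(|\cA_\theta|-|S_\theta|\big)\,d\theta+3N .\]
Comparing with~\eqref{eq:centre}, some $\theta$ satisfies
\[|\cA_\theta|-|S_\theta|\ge D-4\gamma N-\frac{2N\,(3+\ln(L+1))}{L}\ge D-5\gamma N,\]
where we used $6+24\ln N\le100\ln N=\gamma L$.
\end{proof}

The whole procedure is given in Algorithm~\ref{algo:main}. In \textsc{Insert}, the terminals $u$ and $v$ and the outer set $B\ni u$ are those that make $e$ underfull, and $e'$ is the gadget vertex on the side of $u$. We call the insertion \emph{inner}, \emph{outer} or \emph{unexplored} according to the position of $v$ in the frame.

\begin{algorithm}[h]
\caption{Computing an optimal frame with few probes}\label{algo:main}
\begin{algorithmic}[1]
\State take a maximum matching of $H$, and let $U$ be the set of vertices it covers
\State $I\gets\emptyset$, \ $\cO\gets\{\{v\}:v\in V(H)\setminus U\}$
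\For{$\gamma=2^{-1},2^{-2},\dots,2^{-J}$}\Comment{one phase}
  \Repeat
    \State stabilize the frame and submit the witness of Lemma~\ref{lem:witness}
    \State \textbf{if} an edge $e$ is returned \textbf{then} \Call{Insert}{$e$}
  \Until{no edge is returned}
\EndFor
\Repeat\Comment{final stage}
  \State stabilize the frame with $V(H)\setminus U$ in place of $R$, and submit $(\cO,I)$
  \State \textbf{if} an edge $e$ is returned \textbf{then} \Call{Insert}{$e$}
\Until{no edge is returned}
\Statex
\Procedure{Insert}{$e$}
  \State add $e',e''$ to $H$ and to $U$, with only the edges $ue'$, $e'e''$ and $e''v$
  \State apply Grow$(B,e')$, with $e''$ as the partner of $e'$\label{line:grow}
  \If{$v$ lies in an outer set $B'$}
     \State apply Shrink or Augment to $(\{e''\},B')$
  \ElsIf{$v\in U$}
     \State apply Grow$(\{e''\},v)$
  \EndIf
  \State add the remaining edges of the gadget of $e$ to $H$
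\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:insert}
Let $h$ be the number of parts that contain a terminal.
\begin{enumerate}[(a)]
\item During a phase, an inner insertion multiplies $Z$ by at most $4/5$.
\item Every outer insertion lowers $h$.
\item During a phase, the second Grow of an unexplored insertion is costly and is made from an outer set contained in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y'$ be a height function just after Line~\ref{line:grow}. Its restriction $y$ to the old vertices is a height function of the frame before the insertion, and
\begin{equation}\label{eq:gadget}
F_\rho(y')=F_\rho(y)+y'(e'')-y'(e'),\qquad y'(e')\ge\max\{y(u),y'(e'')\}.
\end{equation}

(a) As $v$ is inner, we also have $y'(e'')\le y(v)$. So $F_{2\gamma}(y')\le F_{2\gamma}(y)-(y(u)-y(v))$. If $y'$ fits a point $x$ with $x_u-x_v\ge2$, then $y(u)-y(v)\ge1$. Hence $\Phi$ drops by at least $1$ on the half-space $\{x_u-x_v\ge2\}$, and it rises nowhere. By Lemma~\ref{lem:witness}(c) and Proposition~\ref{prop:grunbaum}, this half-space has probability at least $1/e$. Thus $Z$ is multiplied by at most $1-\frac1e(1-\frac1e)<\frac45$.

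(b) The sets $B$ and $B'$ are distinct and both contain terminals. If Augment applies, it removes $B'$. If Shrink applies, then $\{e''\}$ and $B'$ belong to $\Gamma(X)$. At that time the only inner neighbour of $e''$ is $e'$. So $e'\in X$ and $B\in\Gamma(X)$, and the sets $B$ and $B'$ are merged.

(c) The operation is costly because $v$ is a terminal. Let $R_0$ be the set $R$ before the insertion; it contains $B$ by Lemma~\ref{lem:witness}(b). After Line~\ref{line:grow}, the set $R_0\cup\{e',e''\}$ is closed and has the same value as $R_0$, so $\Pi$ is unchanged. Apply~\eqref{eq:gadget} to the indicator $y'$ of any new maximizer. Then $y$ is the indicator of an old maximizer, and $y'(e'')=y'(e')$. As $B\subseteq R_0$, we have $y(u)=1$, hence $y'(e'')=1$. So $e''$ lies in the new set $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cardinality}]
Write $d=\df(H^*)$, and recall that $D\ge d$ at all times. When the phase with parameter $\gamma$ ends, Proposition~\ref{prop:duality} and Lemma~\ref{lem:witness}(a) give $D\le d+5\gamma N$. Hence each phase starts with $D\le d+10\gamma N$; for the first phase this follows from~\eqref{eq:def}. We count the insertions of one phase.

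By Lemma~\ref{lem:potentials}(a), the potential $\Pi$ starts at most at $d+10\gamma N$ and stays at least $d-\gamma N$. Every costly Grow is made from a set contained in $R$, either by the definition of stabilization or by Lemma~\ref{lem:insert}(c). By Lemma~\ref{lem:potentials}(b) and (c), there are at most $11N$ costly Grows. In particular, there are at most $11N$ unexplored insertions.

The number $h$ starts at most at $N$. Only a costly Grow can raise it, and by at most $2$. So there are at most $23N$ outer insertions.

Finally, $\ln Z$ starts at most at $L(d+10\gamma N)+N\ln(L+1)$ and stays at least $L(d-2\gamma N)$. Its increases total at most $22N\ln(L+1)$. By Lemma~\ref{lem:insert}(a), the number of inner insertions is at most
\[\frac{12\gamma NL+23N\ln(L+1)}{\ln(5/4)}=O(N\log N).\]
The $J=O(\log N)$ phases therefore use $O(N\log^2N)$ probes.

In the last phase $5\gamma N<1$, so the final stage starts with $D=d$. No Augment can occur from then on, so no terminal returns to $U$. After each stabilization of this stage, $(\cO,I)$ is a witness, and an underfull edge leads to an outer or an unexplored insertion. Each unexplored insertion lowers $|K\cap U|$. Each outer insertion lowers $h+|K\cap U|$. Both quantities are at most $N$ and never increase. So the final stage ends after at most $2N+1$ probes, with the required frame.
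\end{proof}

\section{Underfull Edges for Weighted $b$-Matchings}\label{sec:weighted}

We return to the weighted multi-graph $G$, with $N=\sum_vb_v$. Following~\cite{HK12,Pettie12}, we run Edmonds' primal--dual method~\cite{Edmonds65b} for $W$ rounds and solve one unweighted problem in each round. What has to be checked is that each of these problems is an instance with at most $N$ terminals, and that the dual remains feasible for the edges we have not seen.

Let $E'\subseteq E$ be the multi-set of edges returned so far. The graph $\hat G$ has $b_v$ \emph{copies} of each vertex $v$. For each $e=(u,v,w)\in E'$ it also has two adjacent \emph{gadget vertices} $e_u$ and $e_v$, where $e_u$ is adjacent to all copies of $u$ and $e_v$ to all copies of $v$. All these edges have weight $w$.

A matching of $\hat G$ is \emph{proper} if it covers all gadget vertices. In a proper matching, either $e_u$ is matched to $e_v$ or both are matched to copies. The edges $e$ of the second kind form a $b$-matching $M$, and the proper matching has weight $w(E')+w(M)$.

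We maintain a proper matching $\hat M$, a price $p_x\in\frac12\mathbb Z$ for each vertex $x$ of $\hat G$, and a laminar family $\cL$ of vertex sets of odd size at least $3$. Each $C\in\cL$ has a positive integer value $z_C$. Put
\[\cov(x,x')=p_x+p_{x'}+\sum_{C\in\cL:\ x,x'\in C}z_C .\]
An edge $xx'$ of $\hat G$ is \emph{tight} if $\cov(x,x')$ equals its weight. A matching \emph{fills} $C$ if it has $(|C|-1)/2$ edges inside $C$.

\begin{definition}\label{def:level}
These data are \emph{at level $t$} if the following hold.
\begin{enumerate}[(i)]
\item For every edge $xx'$ of $\hat G$, $\cov(x,x')$ is at least its weight. For every $(u,v,w)\in E\setminus E'$, we have $\cov(x,x')\ge w$ for all copies $x$ of $u$ and $x'$ of $v$.
\item The matching $\hat M$ consists of tight edges and fills every set of $\cL$.
\item For all $C\in\cL$ and $x\in C$, the set $C\setminus\{x\}$ has a perfect matching of tight edges that fills every set of $\cL$ contained in $C$.
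\item Every copy has price at least $t/2$, with equality if it is missed by $\hat M$.
\item All copies of a vertex $v$ have the same price, written $p_v$, and lie in the same sets of $\cL$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:round}
From data at an integer level $t\ge1$, one can obtain data at level $t-1$ with $O(N\log^2N)$ probes.
\end{lemma}

\begin{proof}
\emph{The instance.} Call \emph{nodes} the maximal sets of $\cL$ and the single vertices of $\hat G$ outside them. Let $H$ be the graph on the nodes in which two nodes are adjacent if a tight edge joins them. The terminals are the nodes that contain a copy, so there are at most $N$ of them.

Let $\alpha_v$ be the set of nodes containing a copy of $v$. By (v), two sets $\alpha_u$ and $\alpha_v$ with $u\ne v$ are either disjoint or consist of the same single node. An edge $e=(u,v,w)\in E\setminus E'$ gives the hidden edge $\{\alpha_u,\alpha_v\}$ if these sets are disjoint and $p_u+p_v=w$. Whether $e$ gives an underfull hidden edge depends only on its triple and on known data. So a probe of Section~\ref{sec:matching} is a probe in the sense of Definition~\ref{def:probe}.

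When $e$ is returned, we add it to $E'$, set $p_{e_u}=p_v$ and $p_{e_v}=p_u$, and add $e_ue_v$ to $\hat M$. All new edges are tight. So the data remain at level $t$, and $H$ gains exactly the gadget of Definition~\ref{def:instance}. We apply Theorem~\ref{thm:cardinality} and obtain a frame $(U,I,\cO)$.

As $(\cO,I)$ is a witness and $\df(H)=|\cO|-|I|$, the count in Proposition~\ref{prop:duality} is tight for every maximum matching of $H$. Such a matching therefore matches $I$ into distinct outer sets, matches all but one node of each outer set internally, and is perfect on $U$. Conversely, every node of $\bigcup\cO$ is missed by some maximum matching, as noted after Definition~\ref{def:frame}. Thus $\bigcup\cO$ is exactly the set of nodes missed by some maximum matching, and $I$ is its neighbourhood. In particular, both sets are invariant under the automorphisms of $H$.

\emph{The new matching.} By (ii), $\hat M$ induces a matching of $H$. Using augmenting paths, extend it to a maximum matching $P$ that covers every node covered before. Lift each edge of $P$ to a tight edge of $\hat G$. Inside the nodes covered by $P$ use (iii), and inside the other nodes keep the edges of $\hat M$. The new matching $\hat M$ satisfies (ii), and it misses only vertices that were missed before. So it is proper, and the data are still at level $t$.

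\emph{The new dual.} For $B\in\cO$, let $\hat B$ be the union of its nodes. Lower all prices in $\hat B$ by $1/2$. If $|\hat B|>1$, raise $z_{\hat B}$ by $1$, first adding $\hat B$ to $\cL$ with value $0$ if it is absent. In each inner node, raise all prices by $1/2$. If that node is a set $C\in\cL$, lower $z_C$ by $1$, and delete $C$ if its value becomes $0$. The family $\cL$ remains laminar. We check the five conditions for level $t-1$.

For (i), note that $\cov$ is unchanged on pairs inside a set $\hat B$ or inside a node. It decreases only in two cases. It drops by $1/2$ between a set $\hat B$ and an unexplored node, and by $1$ between two distinct sets $\hat B$ and $\hat B'$. In both cases the inequalities of (i) were strict, because $(\cO,I)$ is a witness with no underfull hidden edge. All slacks are multiples of $1/2$, which settles the first case.

For the second case we show that the slack was an integer. Every node of $\bigcup\cO$ is missed by some maximum matching. The symmetric difference of that matching with $P$ connects the node in $H$ to a node missed by $P$. By (iii), each node is itself connected by tight edges. So each vertex of a set $\hat B$ is connected by tight edges to a missed copy, whose price was $t/2$. The two ends of a tight edge have half-integral prices with an integral sum, so their prices are equal modulo $1$. Hence all prices in the sets $\hat B$ were congruent to $t/2$ modulo $1$, and the slack was indeed an integer.

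For (ii), each edge of $\hat M$ lies inside a node, inside a set $\hat B$, between a set $\hat B$ and an inner node, or between two unexplored nodes. So it stays tight. Moreover $\hat M$ fills each $\hat B$, by the structure of $P$.

Condition (iii) is preserved for the old sets. For a new set $\hat B$ and $x\in\hat B$, use that $H[B]$ is factor-critical to match the nodes not containing $x$, and then apply (iii) inside every node.

For (iv), no price falls by more than $1/2$, and every missed copy lies in a set $\hat B$.

For (v), there is nothing to prove if the copies of $v$ lie in one node. Otherwise they are single nodes with the same neighbours in $H$. By invariance under automorphisms, they are all unexplored, all inner, or all in $\bigcup\cO$. In the last case, suppose that one of them lies in an outer set $B$ with $|B|>1$. It has a neighbour in $B$, and this neighbour is adjacent to all copies of $v$. As distinct outer sets are not adjacent, all copies of $v$ lie in $B$. So in every case the copies of $v$ are treated alike.
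\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $E'$, $\hat M$ and $\cL$ empty, and with all prices equal to $W/2$. These data are at level $W$. Applying Lemma~\ref{lem:round} $W$ times gives data at level $0$, after $O(W\cdot N\log^2N)$ probes. Let $M$ be the $b$-matching given by $\hat M$. By (ii) and (iv),
\[w(E')+w(M)=w(\hat M)=\sum_xp_x+\sum_{C\in\cL}z_C\,\frac{|C|-1}2 .\]

We now represent $M_G$ by disjoint pairs of vertices of $\hat G$. Assign the edges of $M_G$ at each vertex to distinct copies. For $e\in M_G\setminus E'$, pair its two copies. For $e\in M_G\cap E'$, pair them with $e_u$ and $e_v$. For $e\in E'\setminus M_G$, pair $e_u$ with $e_v$. By (i), the sum of $\cov$ over these pairs is at least $w(E')+w(M_G)$. The pairs cover all gadget vertices, the copies have non-negative prices, and at most $(|C|-1)/2$ pairs lie inside any $C\in\cL$. So the same sum is at most the right-hand side above. Hence $w(M)\ge w(M_G)$.

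The variant whose cost depends on $\max(|M_G|,n)$ is described in Appendix~\ref{app:capacities}.
\end{proof}

\section{Application to Communication and Query Models}\label{sec:applications}

It remains to implement a probe in each model.

\begin{proof}[Proof of Theorem~\ref{thm:communication}]
Both players simulate the algorithm of Theorem~\ref{thm:main}. It is deterministic, so they agree on every probe. Alice sends a suitable edge of hers, or says that she has none; in the latter case Bob does the same. This costs $O(\log(nW))$ bits per probe. For unweighted matchings we have $N=n$ and $W=1$, which gives $O(n\log^3n)$ bits. The general bound follows from the second statement of Theorem~\ref{thm:main}.
\end{proof}

For quantum queries we use the following result, as was done in~\cite{KW21}.

\begin{proposition}[from Lin and Lin~\cite{LL16}]\label{prop:linlin}
Suppose that a deterministic algorithm computes a function of a bit string with at most $T$ queries, and that on every input at most $Q$ of these queries are answered by $1$, where $Q\ge1$. Then the function can be computed with bounded error using $O(\sqrt{TQ})$ quantum queries.
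\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
(i) To answer a probe, scan in a fixed order the specified pairs that have never been queried, and stop at the first edge. Every pair queried earlier is a non-edge or has already been returned, so this answer is valid. Over the whole execution each pair is queried at most once, and each probe produces at most one answer $1$. Proposition~\ref{prop:linlin} applies with $T=n^2$ and $Q=O(n\log^2n)$.

(ii) With unit weights and capacities there is one round, and its terminals are the vertices of $G$. A witness $(\cA,S)$ divides $V\setminus S$ into the classes $B\cap V$, for $B\in\cA$, and one class holding the remaining vertices. The underfull edges are the edges not yet returned that join two different classes.

Number the classes in binary. Each bit splits $V\setminus S$ into two sides, and every underfull edge crosses one of these $O(\log n)$ splits. The number of edges between two disjoint sets $X$ and $Y$ is determined by the cut values of $X$, $Y$ and $X\cup Y$, and we can subtract the edges already returned. So we can find a split crossed by a new edge, if there is one. Halving each side in turn then locates such an edge. A probe thus costs $O(\log n)$ cut queries.
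\end{proof}

\begin{thebibliography}{99}

\bibitem{AB21}
Sepehr Assadi and Soheil Behnezhad.
\newblock Beating two-thirds for random-order streaming matching.
\newblock In {\em ICALP}, 2021.

\bibitem{AJX26}
Sepehr Assadi, Max Jiang, and Mars Xiang.
\newblock Semi-streaming matching in a single pass II: Greedy is optimal.
\newblock arXiv:2607.14656, 2026.

\bibitem{Bernstein20}
Aaron Bernstein.
\newblock Improved bounds for matching in random-order streams.
\newblock In {\em ICALP}, 2020.

\bibitem{BS15}
Aaron Bernstein and Cliff Stein.
\newblock Fully dynamic matching in bipartite graphs.
\newblock In {\em ICALP}, 2015.

\bibitem{BDFLS04}
Aija Berzina, Andrej Dubrovsky, Rusins Freivalds, Lelde Lace, and Oksana Scegulnaja.
\newblock Quantum query complexity for some graph problems.
\newblock In {\em SOFSEM}, 2004.

\bibitem{BBEMN22}
Joakim Blikstad, Jan van den Brand, Yuval Efron, Sagnik Mukhopadhyay, and Danupon Nanongkai.
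\newblock Nearly optimal communication and query complexity of bipartite matching.
\newblock In {\em FOCS}, 2022.

\bibitem{Edmonds65b}
Jack Edmonds.
\newblock Maximum matching and a polyhedron with 0,1-vertices.
\newblock {\em J. Res. Nat. Bur. Standards}, 69B:125--130, 1965.

\bibitem{Edmonds65a}
Jack Edmonds.
\newblock Paths, trees, and flowers.
\newblock {\em Canad. J. Math.}, 17:449--467, 1965.

\bibitem{FHM26}
Alireza Farhadi, Mohammadtaghi Hajiaghayi, and Mohammad Mahdavi.
\newblock Maximum-weight matching in random-order streams: A one-pass $(1-\epsilon)$-approximation.
\newblock arXiv:2611.17248, 2026.

\bibitem{FKMSZ05}
Joan Feigenbaum, Sampath Kannan, Andrew McGregor, Siddharth Suri, and Jian Zhang.
\newblock On graph problems in a semi-streaming model.
\newblock {\em Theor. Comput. Sci.}, 348(2--3):207--216, 2005.

\bibitem{Grunbaum60}
Branko Gr\"unbaum.
\newblock Partitions of mass-distributions and of convex bodies by hyperplanes.
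\newblock {\em Pacific J. Math.}, 10:1257--1261, 1960.

\bibitem{HMT88}
Andr\'as Hajnal, Wolfgang Maass, and Gy\"orgy Tur\'an.
\newblock On the communication complexity of graph properties.
\newblock In {\em STOC}, 1988.

\bibitem{HK12}
Chien-Chung Huang and Telikepalli Kavitha.
\newblock Efficient algorithms for maximum weight matchings in general graphs with small edge weights.
\newblock In {\em SODA}, 2012.

\bibitem{HS22}
Chien-Chung Huang and Fran\c{c}ois Sellier.
\newblock Maximum weight $b$-matchings in random-order streams.
\newblock In {\em ESA}, 2022. arXiv:2207.03863.

\bibitem{IKLSW12}
G\'abor Ivanyos, Hartmut Klauck, Troy Lee, Miklos Santha, and Ronald de Wolf.
\newblock New bounds on the classical and quantum communication complexity of some graph properties.
\newblock In {\em FSTTCS}, 2012.

\bibitem{KW21}
Shelby Kimmel and R.~Teal Witter.
\newblock A query-efficient quantum algorithm for maximum matching on general graphs.
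\newblock In {\em WADS}, 2021.

\bibitem{LL16}
Cedric Yen-Yu Lin and Han-Hsuan Lin.
\newblock Upper bounds on quantum query complexity inspired by the Elitzur--Vaidman bomb tester.
\newblock {\em Theory of Computing}, 12(18):1--35, 2016.

\bibitem{LP86}
L\'aszl\'o Lov\'asz and Michael~D. Plummer.
\newblock {\em Matching Theory}.
\newblock North-Holland, 1986.

\bibitem{LV07}
L\'aszl\'o Lov\'asz and Santosh Vempala.
\newblock The geometry of logconcave functions and sampling algorithms.
\newblock {\em Random Struct. Algorithms}, 30(3):307--358, 2007.

\bibitem{MV80}
Silvio Micali and Vijay~V. Vazirani.
\newblock An $O(\sqrt{|V|}\cdot|E|)$ algorithm for finding maximum matching in general graphs.
\newblock In {\em FOCS}, 1980.

\bibitem{OpenAI26}
OpenAI.
\newblock Almost-linear-time maximum-cardinality matching in general graphs.
\newblock Preprint, \url{github.com/openai/math}, 2026.

\bibitem{Pettie12}
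Seth Pettie.
\newblock A simple reduction from maximum weight matching to maximum cardinality matching.
\newblock {\em Inf. Process. Lett.}, 112(23):893--898, 2012.

\bibitem{SW19}
Thatchaphol Saranurak and Di Wang.
\newblock Expander decomposition and pruning: Faster, stronger, and simpler.
\newblock In {\em SODA}, 2019.

\bibitem{Tutte54}
William~T. Tutte.
\newblock A short proof of the factor theorem for finite graphs.
\newblock {\em Canad. J. Math.}, 6:347--352, 1954.

\bibitem{VWW20}
Santosh~S. Vempala, Ruosong Wang, and David~P. Woodruff.
\newblock The communication complexity of optimization.
\newblock In {\em SODA}, 2020.

\bibitem{Zhang05}
Shengyu Zhang.
\newblock On the power of Ambainis lower bounds.
\newblock {\em Theor. Comput. Sci.}, 339(2--3):241--256, 2005.

\end{thebibliography}

\appendix

\section{Vertices with Large Unused Capacity}\label{app:capacities}

The total capacity $N$ may be much larger than $|M_G|$. Here we carry out a round of Lemma~\ref{lem:round} with $O(\max(|M_G|,n)\cdot\log^4N)$ probes, which proves the second statement of Theorem~\ref{thm:main}. Only the computation of the frame changes.

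At the start of the round, for each vertex $v$ with more than two missed copies, we \emph{set aside} all but two of its missed copies. The copies of such a vertex are single nodes, since a set of $\cL$ contains at most one missed vertex. Copies that are not set aside are \emph{present}. We then repeat the following \emph{run}.
\begin{enumerate}
\item Apply Theorem~\ref{thm:cardinality} to the instance without the copies set aside. Augment the matching to a maximum one of this instance, as in Lemma~\ref{lem:round}.
\item Call a vertex \emph{short} if it has a copy set aside and fewer than two missed copies present. If no vertex is short, stop. Otherwise double the number of present copies of each short vertex, or bring back all its copies if there are not enough.
\end{enumerate}

\emph{Correctness.} When we stop, each vertex with a copy set aside has two missed copies present. They lie in different outer sets, because a maximum matching misses at most one node in each. By the argument given for (v) in Lemma~\ref{lem:round}, these outer sets are singletons. We bring back the remaining copies as further singleton outer sets. They have the same neighbours and the same hidden edges as the present copies. We thus obtain a frame of the full instance for which $(\cO,I)$ is a witness with no underfull hidden edge, as Lemma~\ref{lem:round} requires.

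\emph{Cost of a run.} Covered copies stay covered. So a vertex of degree $d_v$ in the current $b$-matching has at most $2d_v+2$ copies present. As the weights are positive, $M_G$ is maximal, and so every $b$-matching has at most $2|M_G|$ edges. A run therefore has at most $8|M_G|+2n$ terminals, and also at most $N$. It uses $O(\max(|M_G|,n)\cdot\log^2N)$ probes.

\begin{lemma}
There are $O(\log^2N)$ runs in a round.
\end{lemma}

\begin{proof}
Let $H^\circ$ be the graph of the full instance, with all copies present and all hidden edges revealed. We view the current matching as a matching of $H^\circ$, by adding $e'e''$ for each hidden edge $e$. Its \emph{gap} is the number of edges by which it falls short of a maximum matching of $H^\circ$. The gap is initially at most $N$ and never increases.

Consider a moment when the gap is $g>0$. Fix a maximum matching $P^\circ$ of $H^\circ$ that covers all currently covered nodes. Let $A$ be the set of copies that are currently set aside and are covered by $P^\circ$. Then $|A|\le2g$.

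Suppose that Step~1 of a later run ends with a matching $P$ of gap at least $g/2$. The symmetric difference of $P$ and $P^\circ$ contains at least $g/2$ disjoint augmenting paths for $P$. A copy that is still set aside is missed by $P$. It can thus occur on these paths only as an end, and it then belongs to $A$. Each path has an end that is set aside and is a copy of a short vertex. Otherwise we could replace its set-aside ends by distinct missed copies that are present, and $P$ would not be maximum in the instance of this run.

Charge each path to such an end. An element of $A$ is charged at most $\log_2N$ times, because its vertex is short at most that many times. So at most $4\log_2N$ runs end with a gap of at least $g/2$. Hence the gap reaches $0$ within $O(\log^2N)$ runs. After that the set of covered copies no longer changes, and one more doubling leaves no short vertex.
\end{proof}

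\end{document}
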